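\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\tM}{\tilde M}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{\bf The rank threshold for positive Ricci curvature on vector bundles over nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sum of six or more copies of any complex line bundle over a torus carries a complete metric of positive Ricci curvature, and there is a similar explicit bound over every nilmanifold. Six cannot be replaced by four: in rank at most nine, the first Pontrjagin class obstructs nonnegative Ricci curvature on vector bundles over high-dimensional tori.
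\end{abstract}

\section{Introduction}

A vector bundle over a torus carries a complete metric with $\sec\ge0$ only if some finite cover trivializes it \cite{OW}. For Ricci curvature the answer depends on the rank. M.~Anderson \cite{And} ruled out $\Ric>0$ in rank $\le2$ (see \cite{CMS} for the corresponding rigidity theorem), while trivial bundles of rank $\ge3$ have $\Ric>0$ \cite{BB}.

I.~Belegradek and G.~Wei \cite{BW1} proved that, for a complex line bundle $L$ over a nilmanifold, the Whitney sum $kL$ of $k$ copies of $L$ has a complete metric with $\Ric>0$ once $k$ is large enough. In \cite{BW2} they treated arbitrary bundles after adding a trivial summand of large rank. In both papers the rank obtained depends on the bundle. They asked whether most vector bundles over tori admit $\Ric\ge0$ \cite[Question 1.3]{BW1}, and what the obstructions in small rank are. To our knowledge, no obstruction over tori has been known in any rank $\ge3$.

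For a nilmanifold $P$ let $\pi^{(1)}=\pi_1(P)\supset\pi^{(2)}\supset\cdots$ be the lower central series, and set
\[D(P)=\sum_j j(j-1)\operatorname{rank}\big(\pi^{(j)}/\pi^{(j+1)}\big).\]
A principal circle bundle $P$ over an $s$-step nilmanifold $N$ is a nilmanifold with $D(P)\le D(N)+s(s+1)$. Over a torus, $D(P)\le2$. Our two main results follow; \ref{exist} and \ref{tori} are their technical versions.

\begin{thm}\label{main1}
Let $L$ be a complex line bundle over a nilmanifold, with unit circle bundle $P$. Then the total space of $kL$ admits a complete metric with $\Ric>0$ for every $k\ge2D(P)+2$. If $L$ is a complex line bundle over a torus, or over any closed manifold with $\Ric\ge0$, this holds for every $k\ge6$.
\end{thm}

\begin{thm}\label{main2}
Let $M$ be a complete open manifold with $\Ric\ge0$ which is homotopy equivalent to the torus $T^n$ and has dimension $n+q$, where $q\le9$. Then $p_1(M)\in H^4(T^n,\Z)$ vanishes on a subtorus of codimension at most $500q$.
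\end{thm}

Theorem~\ref{main2} assumes no symmetry, sectional curvature bound or growth condition. It shows that the least number of copies which works for all line bundles over all tori is five or six. For two related families we get the exact answer.

\begin{cor}\label{sharp}
Let $n\ge10^4$ be even, let $L$ be a line bundle over $T^n$ whose Chern class is a nondegenerate $2$-form, and let $P$ be its circle bundle. For $k\ge1$ and $q\ge2$, the following holds for complete metrics on the total spaces.
\begin{center}
\begin{tabular}{l|c|c}
 & no metric with $\Ric\ge0$ & a metric with $\Ric>0$\\ \hline
$kL$ & $k\le4$ & $k\ge6$\\
$L\oplus\R^{q-2}$ & $q\le9$ & $q\ge11$\\
$kL\oplus\R$ & $k\le4$ & $k\ge5$\\
$P\times\mathbb C^k$ & $k\le4$ & $k\ge5$
\end{tabular}
\end{center}
\end{cor}

For large $n$, a generic $4$-form on $\R^n$ vanishes on no subspace of codimension $4500$, by a dimension count. In this sense the question of \cite{BW1} has a negative answer in ranks up to nine. Our methods leave rank ten undecided.

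\begin{quest}
For $L$ as in Corollary~\ref{sharp}, does $5L$ admit a complete metric with $\Ric\ge0$?
\end{quest}

We also make no claim that $2D(P)+2$ is nearly optimal over other nilmanifolds, and Theorem~\ref{main2} says nothing about tori of small dimension.

The closest recent work is by D.~Navarro, J.~Pan and X.~Zhu \cite{NPZ}. They bound the dimension from below in terms of the nilpotency step of $\pi_1$, assuming sublinear diameter growth. Under that assumption their theorem gives the obstruction in the last row of the table. It does not apply to the other rows, where $\pi_1$ is abelian.

Let us outline the proofs. For Theorem~\ref{main1} we keep the ansatz of \cite{Wei,BW1}, a circle quotient of a warped product on $P\times\R^q$. We take the exponents from the lower central series and remove the structure constants by scaling, as is done for the Heisenberg $3$-manifold in \cite[Example 1.4]{NPZ}. Over a torus the circle shrinks roughly like $1/r$. This costs $2/r^2$ in radial Ricci curvature, and each of the other $q-2$ spherical directions supplies $1/(4r^2)$, whence $q\ge11$.

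Theorem~\ref{main2} recovers this count for an arbitrary metric. We first use the entropy formula for the heat kernel to show that, when $q\le9$, many points at distance about $R$ have almost Euclidean neighborhoods of radius $R^{-0.93}$. Gradient flows of equivariant harmonic functions commute up to errors of order $1/R$, which is much smaller. Moving a Euclidean neighborhood along these flows therefore sweeps out $4$-tori over which $TM$ is trivial.

Theorem~\ref{main1} rests on section~\ref{s:metric} alone. Sections~\ref{s:heat}--\ref{s:collapse} produce the Euclidean neighborhoods, and sections~\ref{s:flows} and~\ref{s:close} produce the tori. The results above are deduced in section~\ref{s:appl}. The Appendix contains three auxiliary lemmas.

\section{Choosing the warping functions}\label{s:metric}

\begin{prop}\label{exist}
{\rm(1)} Let $P$ be a principal circle bundle over a nilmanifold with $D=D(P)>0$, or over a closed manifold with $\Ric\ge0$, in which case put $D=2$. Every vector bundle of rank $q\ge4D+3$ associated with $P$ admits a complete metric with $\Ric>0$.

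{\rm(2)} For any nilmanifold $P$, so does $P\times\R^q$ if $q\ge\max\{4D(P)+2,4\}$.
\end{prop}

\begin{proof}
A nilmanifold $P$ is the product of a compact one and a Euclidean space. Present it accordingly as a quotient of a nilpotent group with Lie algebra $\mathfrak g$. In case (1) the circle acts through a central one-parameter subgroup \cite[section 6]{BW1}. Choose a basis $X_i$ of $\mathfrak g$ and weights $w_i\ge1$ so that the $X_i$ with $w_i\ge j$ span the $j$th term of the lower central series. Then $[X_i,X_j]$ involves only those $X_l$ with $w_l\ge w_i+w_j$.

Over a closed base with $\Ric\ge0$, choose instead a connection with harmonic curvature. Let $X_i$ consist of a local horizontal orthonormal frame, with weights $1$, and the generator of the circle, with weight $2$. In both situations $D=\sum w_i(w_i-1)$.

For small $\eps>0$ and large $\Lambda$ put
\[\varrho=(1+r^2)^{-1},\quad \beta_i=(1+\eps)w_i-1,\quad h_i=\Lambda\varrho^{\beta_i/2},\quad f=r\varrho^{1/4}.\]
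Let $g_r$ be the metric on $P$ in which the $X_i/h_i$ are orthonormal. Then $g_r+dr^2+f^2ds^2_{q-1}$ is a smooth complete metric on $P\times\R^q$. In case (1) the bundle is its quotient by a free isometric circle action. Let $W$ be the unit vector along the orbit; in case (2) let $W=0$. By O'Neill's formula it suffices to show that
\begin{equation}\label{oneill}
\Ric(X,X)-\Rm(X,W,W,X)\ge c\varrho|X|^2
\end{equation}
for some $c>0$. By continuity we may assume $r>0$.

By the Gauss and Codazzi equations, $\Rm$ is the sum of three tensors. The first is the curvature tensor of $g_r$. The second is formed from covariant derivatives of the second fundamental form of the levels of $r$. The third, $\Rm_0$, is diagonal as an operator on bivectors. With $S$ denoting a spherical direction, its sectional curvatures satisfy
\begin{gather*}
K_{rS}=-\frac{f''}f\ge\frac\varrho4,\qquad K_{SS}=\frac{1-f'^2}{f^2}\ge\frac\varrho2,\qquad K_{ri}=-\frac{h_i''}{h_i}\ge-\beta_i(1+\beta_i)\varrho,\\
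K_{iS}=-\frac{h_i'f'}{h_if}\in\Big[\frac{\beta_i\varrho}2,\beta_i\varrho\Big],\qquad K_{ij}=-\frac{h_i'h_j'}{h_ih_j}\in[-\beta_i\beta_j\varrho,0].
\end{gather*}
If $w_l\ge w_i+w_j$, then $h_l/(h_ih_j)\le\varrho^{1/2}/\Lambda$. Also $|h_i'/h_i|\le\beta_i\varrho^{1/2}$. For a nilmanifold the first two tensors are therefore $O(\varrho/\Lambda)$. Over a base with $\Ric\ge0$ this still holds for the second tensor, and the first contributes at least $-C\varrho|X|^2/\Lambda^2$ to (\ref{oneill}). Indeed, the $P$-component of $W$ is vertical, and harmonicity kills the mixed Ricci terms of $g_r$.

Write $X=x\partial_r+Y+U$ and $W=Z+T$, with $Y,Z$ tangent to $P$ and $U,T$ tangent to the sphere. Since $K_{ij}\le0$,
\[\Rm_0(X,W,W,X)\le x^2\Big(K_{rS}|T|^2+\sum K_{ri}Z_i^2\Big)+K_{SS}|U|^2|T|^2+\sum K_{iS}|Y_iT-Z_iU|^2.\]
So, with $\kappa=|W|^2\in\{0,1\}$, the contribution of $\Rm_0$ to (\ref{oneill}) is at least $\varrho$ times
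\begin{multline*}
\Big(\frac{q-1-\kappa}4-\sum\beta_i(1+\beta_i)\Big)x^2+\Big(\frac{q-3-2\kappa}2-\sum\beta_j\Big)\sum\beta_iY_i^2\\
+\Big(\frac{q-2-\kappa}2-2\kappa\max\beta_i\Big)|U|^2.
\end{multline*}
As $\eps\to0$ we have $\sum\beta_i(1+\beta_i)\to D$ and $\sum\beta_i\to\sum(w_i-1)\le D/2$. Hence all three coefficients are positive for small $\eps$. Fixing such an $\eps$ and taking $\Lambda$ large gives (\ref{oneill}).
\end{proof}

\section{Differentiating the heat kernel}\label{s:heat}

In sections~\ref{s:heat}--\ref{s:close} and the Appendix, manifolds are complete, connected, $m$-dimensional and have $\Ric\ge0$. The symbols $\lesssim$ and $\asymp$ hide constants depending on $m$ and on data fixed beforehand, but never on the large scale $R$ introduced below. We write $|B|$ for the volume of $B$, and $\Psi(\eps)$ for a quantity that tends to $0$ with $\eps$.

Let $K_s(x,y)$ be the heat kernel, $K_s(x)=K_s(x,x)$, and $d=d(x,y)$. We use the standard estimates \cite{LY,SC,SZ}: for each fixed small $\eps>0$,
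\begin{gather}
e^{-d^2/((4-\eps)s)}\lesssim|B(x,\sqrt s)|\,K_s(x,y)\lesssim e^{-d^2/((4+\eps)s)},\label{gauss}\\
\sqrt s\,|\nabla K_s|+s|\Delta K_s|\lesssim K_{2s},\qquad \sqrt s\,|\nabla\log K_s|\lesssim1+d/\sqrt s.\label{grad}
\end{gather}
By the Li--Yau inequality, $s^{m/2}K_s(x,y)$ is nondecreasing in $s$. In particular so is
\[\theta_s(x)=(4\pi s)^{m/2}K_s(x)\ge1.\]
This number is close to $1$ only if the manifold is almost Euclidean around $x$ at scale $\sqrt s$; see~\ref{rigid}.

The next formula is a pointwise version of the commutator identity of \cite{AT}. With $w=K_u(x,\cdot)$ and $w'=K_{s-u}(y,\cdot)$, define the symmetric tensor field
\[J_{x,y}=\int_0^{s/2}\big(dw\otimes dw'+dw'\otimes dw-\dv(w\nabla w')\,g\big)du-\tfrac12K_{s/2}(x,\cdot)K_{s/2}(y,\cdot)\,g.\]
From (\ref{gauss}), (\ref{grad}) and the triangle inequality,
\begin{equation}\label{Jbound}
|J_{x,y}(z)|\lesssim K_s(x)\,e^{-d(x,y)^2/(Cs)}\int_0^s\frac{K_{Cu}(x,z)}{\sqrt{us}}\,du.
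\end{equation}

\begin{lem}\label{var}
For a smooth compactly supported vector field $V$,
\[(V_x+V_y)K_s(x,y)=\int\lp\nabla V,J_{x,y}+J_{y,x}\rp .\]
\end{lem}

\begin{proof}
Integration by parts gives
\begin{align*}
\frac d{du}\int w\,Vw'&=\int\Delta w\,Vw'+\Delta w'\,Vw+w\Delta w'\dv V\\
&=\int\dv(w\nabla w')\dv V-\lp\nabla V,dw\otimes dw'+dw'\otimes dw\rp .
\end{align*}
At $u=0$ the integral $\int w\,Vw'$ equals $V_xK_s(x,y)$. Integrate over $[0,s/2]$ and add the same identity with $x,y$ interchanged. The two terms at $u=s/2$ add up to $-\int K_{s/2}(x,\cdot)K_{s/2}(y,\cdot)\dv V$.
\end{proof}

By (\ref{Jbound}) and a cutoff, the formula persists if $|V|+|\nabla V|$ is integrable against $K_t(o,\cdot)$ for some point $o$ and some $t\ge C's$.

Put $\hat K_s(x,y)=K_s(x,y)/\sqrt{K_s(x)K_s(y)}$. Part (2) below follows the idea of Bru\`e and Semola \cite{BS}, who replace the distance by a Green function. Related distortion estimates appear in \cite{KW}.

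\begin{cor}\label{lusin}
Suppose $V$ and $\nabla V$ are bounded, and let $F$ be the centered maximal function of $|\nabla V|$.

{\rm(1)} $|V\log K_s|(x)\lesssim F(x)$ and $|(V_x+V_y)\hat K_s(x,y)|\lesssim(F(x)+F(y))e^{-d^2/(Cs)}$.

{\rm(2)} If $x(t)$ and $y(t)$ are trajectories of $V$ and of another field $V'$, and $\int_0^1F(x(t))+F(y(t))\,dt\lesssim1$, then
\[d(x(1),y(1))\lesssim d(x(0),y(0))+\sup|V-V'|.\]
\end{cor}

\begin{proof}
Part (1) follows from \ref{var} and (\ref{Jbound}), because $\int K_u(x,\cdot)|\nabla V|\lesssim F(x)$ and $K_s(x)/K_s(y)\lesssim(1+d/\sqrt s)^m$. For (2) let $G=\int_0^\infty\hat K_s\,s^{-3/2}ds$. Then $G\asymp1/d$ and $|\nabla G|\lesssim1/d^2$, and by (1), $|(V_x+V_y)G|\lesssim(F(x)+F(y))G$. Hence, whenever $x(t)\ne y(t)$, the function $\phi=1/G(x(t),y(t))$ satisfies $\phi'\lesssim(F(x)+F(y))\phi+\sup|V-V'|$. Apply Gronwall's inequality.
\end{proof}

\section{Setting up the covering}\label{s:cover}

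From now on $M$ is open, $\tM\to M$ is a connected regular covering with deck group $\Gamma=\Z^n$, and $m=n+q$. Fix $o\in\tM$. Balls in $\tM$ and in $M$ are denoted by $B$ and $B_M$, and $\theta_s$ refers to $\tM$. Let $\Gamma(x,r)=\{\gamma: d(x,\gamma x)\le r\}$. Tiling $\tM$ by Dirichlet domains centered on the orbit of $x$, and using volume doubling, gives
\begin{equation}\label{count}
|B(x,r)|\asymp\#\Gamma(x,r)\,|B_M(x,r)|,\qquad \#\Gamma(x,\lambda r)\lesssim\lambda^m\,\#\Gamma(x,r)\quad(\lambda\ge1).
\end{equation}
The same tiling shows that the average of a $\Gamma$-invariant nonnegative function over $B(x,r)$ is at most a constant times its average over $B_M(x,r)$. Since $\#\Gamma(o,R)\gtrsim R^n$, we get $|B_M(o,R)|\lesssim R^q$ for $R\ge1$, as in \cite{And}.

We use three kernels on $\tM$: its own heat kernel $\tilde K$, the lift $K^M$ of the heat kernel of $M$, and, for a finite nonempty $A\subset\Gamma$,
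\[K^A_s(x,y)=\frac1{\#A}\sum_{\gamma,\gamma'\in A}\tilde K_s(\gamma x,\gamma'y)=\sum_\gamma\chi(\gamma)\tilde K_s(x,\gamma y).\]
Here $\chi$ is supported in $A-A$, $0\le\chi\le1$ and $\sum\chi=\#A$. In particular $K^A\le K^M$. To each of the three kernels we attach a $\Gamma$-invariant function and a $\Gamma$-invariant tensor,
\[\delta_s(x)=-2s\,\partial_s\log K_s(x),\qquad \Pi_s(x)=\frac{2s\,d_xd_yK_s(x,y)|_{y=x}}{K_s(x)},\]
decorated in the same way as the kernel. For a heat kernel, $\Pi_s$ is a normalization of the pullback metric of \cite{BBG,AHPT}.

Up to a constant, $K_s^A(x)$ is the squared $L^2$ norm of $\sum_{\gamma\in A}\tilde K_{s/2}(\gamma x,\cdot)$, and the heat kernels have similar expressions. So in each case $K_s(x)$ is nonincreasing and convex in $s$, $0\le\delta_s\le m$, and, by (\ref{grad}), $0\le\Pi_s\lesssim I$.

Call a pair $(x,r)$ \emph{$\eps$-flat} in a manifold if $B(x,r/\eps)$ is $\eps r$-close, in the pointed Gromov--Hausdorff sense, to a ball of the same radius in a Euclidean space of some dimension. Most pairs are flat by~\ref{flat}.

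\begin{lem}\label{blow}
Consider a sequence $(\tM_i\to M_i,A_i,x_i)$ such that $(\tM_i,x_i)\to\R^{\tilde p}$ and $(M_i,x_i)\to\R^p$; note that $p\ge1$. Take $s=1$.

{\rm(1)} For each kernel, $K_1(y)/K_1(x_i)\to1$. Also $\tilde\delta\to\tilde p$, $\delta^M\to p$, and $\theta_1\to1$ if $\tilde p=m$. These limits are uniform at bounded distance from $x_i$.

{\rm(2)} For each kernel, $\tr\Pi-\delta$ and the positive part of $\Pi-I$ tend to $0$ in normalized measure on $B(x_i,1)$. So does $\lp I-\Pi^A,\Pi^M\rp$.

{\rm(3)} So does $(I-\Pi^A)(\nabla\phi_i,\nabla\phi_i)$, provided that $|\nabla\phi_i|\le C$ and $\Delta\phi_i\to0$ uniformly on balls $B(x_i,r_i)$ with $r_i\to\infty$, and $\phi_i(\gamma x_i)-\phi_i(x_i)\to0$ uniformly in $\gamma\in A_i-A_i$.
\end{lem}

\begin{proof}
We may pass to subsequences. The renormalized volumes converge to multiples of Lebesgue measure, and no renormalization is needed if $\tilde p=m$ \cite{CC,Col}. The correspondingly renormalized heat kernels converge locally uniformly to the Euclidean ones \cite{AHT}.

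The deck groups converge to a closed abelian group of isometries of $\R^{\tilde p}$ with quotient $\R^p$ \cite{FY}. Lines in the quotient lift to lines, so the orbits are the fibers of an orthogonal projection $\R^p\times\R^l\to\R^p$. Each element of a transitive abelian group of isometries of $\R^l$ has constant displacement, so it is a translation. Thus the limit group is $\R^l$.

For $r\ge1$, the inequality $K^A_{r^2}(x_i)\le K^A_1(x_i)$ and (\ref{gauss}) give
\[\sum_{\gamma\in\Gamma(x_i,r)}\chi(\gamma)\lesssim r^m|B(x_i,1)|K_1^A(x_i).\]
Hence suitable multiples of $\chi$ converge to a measure $\nu$ on $\R^l$ of polynomial growth. Moreover $K^A_s(y,z)/K_1^A(x_i)$ converges locally uniformly to the convolution of $\nu$ with the Euclidean heat kernel, evaluated at $y-z$. This limit is constant on the diagonal. By convexity the derivatives in $s$ converge on the diagonal as well. This proves (1).

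For locally uniformly convergent functions with locally bounded gradients and Laplacians, inner products of gradients converge strongly in $L^1_{\rm loc}$ \cite[Theorem 4.4]{AH}. For each kernel,
\[d_xd_yK_1|_{y=x}=\int d\tilde K_{1/2}(\cdot,z)\otimes dK_{1/2}(\cdot,z)\,dz,\]
and the integral has uniformly small tails. So all complete contractions of the three tensors $\Pi$ and of $d\phi_i$ converge in measure to their Euclidean counterparts. In the limit, $\tr\Pi=\delta$, $\tilde\Pi$ is the identity of $\R^{\tilde p}$, $\Pi^M$ is the projection onto $\R^p$, and
\[\Pi^A=I-\frac{\int v\otimes v\;e^{-|v|^2/4}\,d\nu(v)}{2\int e^{-|v|^2/4}\,d\nu(v)}.\]
Since traces of powers determine eigenvalues, (2) follows. In (3), $\phi_i-\phi_i(x_i)$ converges to a Lipschitz harmonic function, hence to a linear one. It vanishes on the support of $\nu$, so the last formula gives the claim.
\end{proof}

\section{Controlling the collapse}\label{s:collapse}

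We now compare the entropy formulas on $M$ and on $\tM$. For other recent uses of heat entropy together with pullback metrics or local volumes, see \cite{Ge} and \cite[section 5]{Two}. The point of the next statement is that it involves $q$ rather than $m$.

\begin{prop}\label{regular}
Let $\beta>0$ satisfy $(1+2\beta)^2>q-1$, and let $\eps>0$. There are $c>0$ and arbitrarily large $R$ such that $\theta_{R^{-2\beta}}\le1+\eps$ on a subset of $B(o,R)$ of volume at least $c|B(o,R)|$.
\end{prop}

\begin{proof}
The hypothesis is open in $\beta$ and $\theta_s$ is monotone. So it is enough to treat $\theta_{c'R^{-2\beta}}$ for some constant $c'>0$.

\smallskip
\emph{Step 1: entropy.} Let $t=R^2=e^{2\tau}\ge1$, and put
\[\tilde f=-\log\tilde K_t(o,\cdot),\quad f=-\log K^M_t(o,\cdot),\quad \tilde S=2t\Hess\tilde f,\quad S=2t\Hess f.\]
The probability measure $\mu_t=e^{-\tilde f}dx$ projects to $e^{-f}dx$ on $M$. Let $\Lambda$ be large. Denote by $\E$ the expectation over $x$ with law $\mu_t$ and over an independent $v$ uniform in $[\Lambda,\Lambda+\Lambda^2]$. Denote by $\Av$ the limit of $\tau_1^{-1}\int_0^{\tau_1}\E(\cdot)\,d\tau$ as $\tau_1\to\infty$ along a fixed ultrafilter.

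Ni's entropy formula \cite{Ni} and $\Ric\ge0$ show that $\sigma=\E\tr S$ satisfies
\[\sigma=\frac d{d\tau}\E f\in[0,m],\qquad \frac{d\sigma}{d\tau}\le2\sigma-2\E|S|^2.\]
Thus $\Av|S|^2\le\Av\tr S$. By (\ref{gauss}), $\E f=\log|B_M(o,R)|+O(1)$. The same statements hold on $\tM$. By (\ref{count}),
\[b:=\Av\tr\tilde S-\Av\tr S=\lim\frac{\log\#\Gamma(o,R)}{\log R}\ge n,\]
where the limit is along the ultrafilter. Expanding the square gives
\begin{equation}\label{budget}
\Av\big(|I-\tilde S|^2+|S|^2\big)\le m-b\le q.
\end{equation}

\emph{Step 2: three test tensors.} Set
\[s=e^{-2v}R^2,\qquad s'=e^{-2v}R^{-2\beta},\qquad A=\Gamma(o,e^{-2\Lambda-\Lambda^2}R),\]
\[T=I-\tilde\Pi_{s'},\qquad H=\Pi^M_s,\qquad Q=I-\Pi_s^A.\]
Call a quantity \emph{negligible} if it tends to $0$ in probability as $\Lambda\to\infty$, uniformly in $t\ge1$. In this proof $o(1)$ refers to $\Lambda\to\infty$.

By \ref{flat} and (\ref{gauss}), with probability $1-o(1)$ the pairs $(x,\sqrt s)$ and $(x,\sqrt{s'})$ are as flat as we please, both in $M$ and in $\tM$. Outside an event of arbitrarily small probability we have $d(o,x)\le CR$, and there the density of $\mu_t$ is comparable to a constant. So by Fubini's theorem and doubling, the quantities in \ref{blow}(2) are negligible at both scales. They are also bounded. Thus, up to errors that are $o(1)$ in $L^2$,
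\begin{equation}\label{alg}
\begin{gathered}
0\le T,H,Q\le I,\qquad\lp Q,H\rp=0,\\
\tr T=m-\tilde\delta_{s'},\qquad\tr H=\delta^M_s\ge1,\qquad \tr Q=m-\delta^A_s.
\end{gathered}
\end{equation}

\emph{Step 3: the tensors $T$ and $H$.} Let $K$ be the heat kernel of $M$ or of $\tM$, with the integrals below taken over that manifold. Let $V$ be a field with $V,\nabla V\in L^2(\mu_t)$. By \ref{var}, $\E(V\log K_s)=\E\lp\nabla V,\Xi\rp$, where
\[\Xi(z)=\int\frac{2J_{x,x}(z)}{K_s(z)}\cdot\frac{K_s(z)K_t(o,x)}{K_s(x)K_t(o,z)}\,dx .\]
By (\ref{Jbound}), the semigroup property and (\ref{gauss}), for large $\Lambda$ we have
\[|\Xi(z)|\lesssim\sup_{u\le s}\frac{K_{t+Cu}(o,z)}{K_t(o,z)}\lesssim e^{d(o,z)^2/(100t)}.\]
So $\Xi$ is bounded in $L^4(\mu_t)$. At a flat pair $(z,\sqrt s)$ with $d(o,z)\le CR$, the second fraction in $\Xi$ is close to $1$ when $d(x,z)/\sqrt s$ is bounded, by \ref{blow}(1) and (\ref{grad}). It grows at most polynomially in $d(x,z)/\sqrt s$. Replacing it by $1$ therefore causes a negligible error. The remaining integral is computed by the semigroup property:
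\[\int\frac{2J_{x,x}(z)}{K_s(z)}\,dx=\Pi_s-I-\tfrac12(\tr\Pi_s-\delta_s)I.\]
Hence
\begin{equation}\label{first}
\E(V\log K_s)=\E\lp\nabla V,\Pi_s-I\rp+o(1)\,(\E|\nabla V|^2)^{1/2},
\end{equation}
and the same holds with $s'$ in place of $s$.

For a $\Gamma$-invariant Lipschitz function $\phi$, the heat equation gives $\frac d{d\tau}\int\phi\,d\mu_t=\int V\phi\,d\mu_t$, with either $V=2t\nabla f$ or $V=2t\nabla\tilde f$. So, up to the errors in (\ref{alg}) and (\ref{first}),
\[\frac d{d\tau}\E\log\theta_{s'}=-\E\lp T,S\rp-\beta\,\E\tr T,\qquad \frac d{d\tau}\E\log K^M_s=\E\lp H-I,S\rp-\E\tr H,\]
and $S$ may be replaced by $\tilde S$ in the first formula. Now $\log\theta_{s'}\ge0$, while $\E\log K_s^M+\E f$ is bounded in $\tau$ for fixed $\Lambda$. Averaging in $\tau$, we obtain
\begin{equation}\label{TH}
\begin{gathered}
\Av\lp T,S\rp\le-\beta\Av\tr T+o(1),\qquad \Av\lp T,\tilde S-S\rp=o(1),\\
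\Av\lp H,S\rp=\Av\tr H+o(1).
\end{gathered}
\end{equation}

\emph{Step 4: the tensor $Q$.} We claim that
\begin{equation}\label{Q}
\Av\lp Q,\tilde S-S\rp=o(1),\qquad \Av\tr Q\ge m-b-\Av\tr H-o(1).
\end{equation}
The function $e^{-f}$ is the sum of the translates of $e^{-\tilde f}$, and $Q$ is invariant. Hence $\int_{\tM}\lp Q,\Hess e^{-\tilde f}\rp=\int_M\lp Q,\Hess e^{-f}\rp$, which means that
\[\E\lp Q,\tilde S-S\rp=2t\,\E\big(Q(\nabla\tilde f,\nabla\tilde f)-Q(\nabla f,\nabla f)\big).\]
On $B(o,CR)$ we have $|\nabla\tilde f|\lesssim1/R$ and $|\Delta\tilde f|\lesssim1/R^2$. Since $\tilde f(\gamma x)=-\log\tilde K_t(\gamma^{-1}o,x)$, for $\gamma\in A-A$ we also have
\[|\tilde f(\gamma x)-\tilde f(x)|\lesssim d(o,\gamma o)/R\lesssim e^{-\Lambda}\sqrt s/R.\]
After rescaling $\sqrt s$ to $1$, Lemma~\ref{blow}(3) thus applies to $R\tilde f/\sqrt s$. It applies likewise to the invariant function $Rf/\sqrt s$. So $tQ(\nabla\tilde f,\nabla\tilde f)$ and $tQ(\nabla f,\nabla f)$ are negligible. They are uniformly integrable by (\ref{grad}), and the first claim follows.

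For the second claim let $\phi(v)=\log(K_s^M(x)/K_s^A(x))$, for all $v\ge0$. Then $\phi\ge0$ and $\phi'=\delta^M_s-\delta^A_s\le m$, so
\[\int_\Lambda^{\Lambda+\Lambda^2}(\delta^A_s-\delta^M_s)\,dv\le\phi(\Lambda)\le\phi(0)+m\Lambda .\]
Elements of $A-A$ move $x$ by at most $2d(o,x)+2R$, and $\sum\chi=\#A$. So (\ref{gauss}) and (\ref{count}) give $\E\phi(0)\le\log(\#\Gamma(o,R)/\#A)+C$. The average of this logarithm in $\tau$ telescopes to $(2\Lambda+\Lambda^2)b$. Dividing by $\Lambda^2$ gives $\Av(\delta_s^A-\delta_s^M)\le b+o(1)$, as claimed.

\smallskip
\emph{Step 5: conclusion.} Let $\kappa=\beta+\frac12$, $W=\frac12Q+\kappa T$ and $U=\frac12Q-\kappa T+H$. Pointwise,
\[|I-\tilde S|^2+|S|^2\ge2\lp I-\tilde S,W\rp+2\lp S,U\rp-|W|^2-|U|^2.\]
By (\ref{TH}) and (\ref{Q}), the first two terms on the right have average at least
\[\Av(\tr Q+4\kappa^2\tr T+2\tr H)-o(1).\]
Also $|W|^2+|U|^2=\frac12|Q|^2+2\kappa^2|T|^2+|H|^2+\lp Q,H\rp-2\kappa\lp T,H\rp$. By (\ref{alg}) this has average at most $\Av(\frac12\tr Q+2\kappa^2\tr T+\tr H)+o(1)$. Now (\ref{budget}) and (\ref{Q}) give
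\[m-b\ge\tfrac12(m-b)+2\kappa^2\Av\tr T+\tfrac12\Av\tr H-o(1).\]
Since $m-b\le q$ and $\Av\tr H\ge1-o(1)$, we conclude that
\[(1+2\beta)^2\Av(m-\tilde\delta_{s'})\le q-1+o(1).\]
So $\Av(m-\tilde\delta_{s'})$ stays a definite amount below $1$ for large $\Lambda$. At flat pairs, $\tilde\delta_{s'}$ is close to an integer, and $\theta_{s'}$ is close to $1$ if that integer is $m$. Fix a large $\Lambda$. Then $\theta_{s'}\le1+\eps$ with probability bounded away from $0$, for arbitrarily large $t$. By (\ref{gauss}) these points fill a definite fraction of a ball $B(o,CR)$. Since $s'\ge e^{-2\Lambda-2\Lambda^2}R^{-2\beta}$, it remains to rename $CR$ as $R$.
\end{proof}

\section{Constructing almost commuting flows}\label{s:flows}

\begin{lem}\label{fields}
For large $R$ there are $\Gamma$-invariant vector fields $V_v$ on $\tM$, linear in $v\in\R^n$ and compactly supported modulo $\Gamma$, with these properties.

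{\rm(1)} $|V_v|\le|v|$, and $V_v=\nabla\lp v,\Phi\rp$ on $\Gamma B(o,3R)$ for a harmonic map $\Phi$ to $\R^n$.

{\rm(2)} The maximal function $F$ of $\sum_i|\nabla V_{e_i}|$ satisfies $\int_{B(o,2R)}F^2\lesssim R^{-2}|B(o,R)|$.

{\rm(3)} If $y\in B(o,R)$ and $F(y)\lesssim1/R$, then the Gram matrix $G(y)=(\lp V_{e_i},V_{e_j}\rp)$ has at least $n-2q$ eigenvalues $\gtrsim1$.
\end{lem}

\begin{proof}
For $c\in\operatorname{Hom}(\Gamma,\R)$ let $\|c\|$ be the maximum of $|c|$ on $\Gamma(o,50R)$. This is a norm for large $R$. Let $\zeta\ge0$ be a cutoff equal to $1$ on $[0,20]$ and to $0$ beyond $30$. On $\Gamma B(o,10R)$ put
\[\phi_c(y)=\frac{\sum_\gamma c(\gamma)\,\zeta(d(y,\gamma o)/R)}{\sum_\gamma\zeta(d(y,\gamma o)/R)}.\]
Then $\phi_c(\gamma y)=\phi_c(y)+c(\gamma)$, and $|\nabla\phi_c|\lesssim\|c\|/R$ by (\ref{count}). Add to $\phi_c$ the lift of the function in $H^1_0(B_M(o,10R))$ that minimizes the energy of the sum. The result is harmonic and linear in $c$. By the Bochner formula and the mean value inequality, its gradient is $\lesssim\|c\|/R$ on $B_M(o,5R)$, and its squared Hessian has average $\lesssim\|c\|^2/R^4$ over $B_M(o,4R)$.

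By John's theorem there is a linear isomorphism $v\mapsto c_v$ with $\|c_v\|\asymp R|v|$. Let $\lp v,\Phi\rp$ be the harmonic function belonging to $c_v$. Cut its gradient off between $B_M(o,3R)$ and $B_M(o,4R)$ to get $V_v$. After scaling by a constant, (1) holds. For (2), radii at most $R$ are handled by the maximal theorem. Averages over larger balls are $\lesssim1/R$ by the remark after (\ref{count}).

For (3), let $\eta$ be small and suppose that $|V_v(y)|\le\eta|v|$ on a subspace of dimension $j$. The implied constants below do not depend on $\eta$. For $v$ in this subspace, the Poincar\'e inequality on dyadic balls about $y$ shows that $|V_v|$ has average $\lesssim\eta|v|$ over $B(y,2\eta R)$. As $|V_v|$ is subharmonic, $|V_v|\lesssim\eta|v|$ on $B(y,\eta R)$.

Let $\pi\colon\Gamma\to\R^j$ have components $c_v/R$, with $v$ running through an orthonormal basis of the subspace. We have just shown that $|\pi|\lesssim\eta^2$ on $\Gamma(y,\eta R)$. On the other hand, the convex hull of $\pi(\Gamma(o,50R))$ is comparable to the unit ball. So there are $\gamma_1,\dots,\gamma_j\in\Gamma(o,50R)$ with $|\sum n_i\pi(\gamma_i)|\gtrsim\max|n_i|$ for all $n_i$.

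The set $\Gamma(y,\eta R)$ spans $\Gamma\otimes\R$ when $R$ is large. Indeed, for each generator $\gamma$, two of the points $y,\gamma y,\dots,\gamma^{C(\eta)}y\in B(o,2R)$ are $\eta R$-close. Take an integer $\lambda\asymp\eta^{-2}$, with a small constant, and form the $\lambda$-fold sumset of $\Gamma(y,\eta R)$. Its translates by $\sum n_i\gamma_i$, $0\le n_i\le1/\eta$, are disjoint and lie in $\Gamma(y,CR/\eta)$. Now \ref{sumset} and (\ref{count}) give $\eta^{-2n-j}\lesssim\eta^{-2m}$. So $j\le2q$ once $\eta$ is a small enough constant.
\end{proof}

Let $\Theta_v$ be the time-one map of $V_v$. It commutes with $\Gamma$, and it preserves volume along trajectories that stay in $\Gamma B(o,3R)$. Put
\[\ell=\lceil R^{1/100}\rceil,\qquad a=\ell^{-93},\qquad h=a/\log\ell .\]
Let $a\le\rho\le\ell$ and $|u|,|v|\le20\rho$. We say that $(u,v)$ is \emph{$\rho$-good at $z$} if
\[d(\Theta_v\Theta_uz,\Theta_{u+v}z)\le h\]
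and $\int_0^1F\,dt\le h/\rho^2$ along each of the three \emph{sides} $\Theta_{tu}z$, $\Theta_{tv}\Theta_uz$ and $\Theta_{t(u+v)}z$.

\begin{lem}\label{triangle}
The points of $B(o,3R/2)$ at which $(u,v)$ is not $\rho$-good have relative volume $\lesssim(\rho^2/(hR))^2\asymp\rho^4\ell^{-14}\log^2\ell$.
\end{lem}

\begin{proof}
The curve $c(t)=\Theta_{(1-t)v}\Theta_{u+tv}z$, $0\le t\le1$, joins the two points to be compared. Let $e(t)$ be $\rho$ times the sum of the integrals of $F$ along the two time-one trajectories leading from $z$ to $c(t)$. The flows preserve volume, so for each $t$ the average of $e(t)^2$ over $z$ is $\lesssim\rho^2/R^2$.

Put $w=u+tv$. Along $r\mapsto\Theta_{rw}z$, the field $Y=\partial_t(\Theta_{rw}z)-rV_v$ satisfies
\[Y(0)=0,\qquad Y'=\nabla_YV_w+r(\nabla_{V_v}V_w-\nabla_{V_w}V_v),\]
and $c'(t)=d\Theta_{(1-t)v}Y(1)$. Hence $|c'(t)|\lesssim\rho e(t)$ whenever $e(t)\le1$. If both $e(t)\le1$ and $e(t')\le1$, two applications of \ref{lusin}(2) give $d(c(t),c(t'))\lesssim\rho|t-t'|$.

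The set $\{e\le1\}$ is closed, because $F$ is lower semicontinuous. Suppose it contains $0$ and $1$. Use the first estimate on this set and the second across each complementary interval. This gives $d(c(0),c(1))\lesssim\rho\int_0^1e$. As $h/\rho\le1$, the lemma follows from Chebyshev's inequality applied to $e(0)$, $e(1)$ and $\int_0^1e$.
\end{proof}

Let $e_0=0$ and let $e_1,\dots,e_m$ be the standard basis of $\R^m$. An \emph{$\eps$-frame} is a tuple $\omega=(y_0,\dots,y_m)$ of points of $\tM$ with
\[\theta_{a^2}(y_0)\le1+\eps,\qquad \big|\hat K_{a^2}(y_i,y_j)-e^{-|e_i-e_j|^2/4}\big|\le\eps\quad\text{for all }i,j.\]
By \ref{rigid} and convergence of heat kernels, $B(y_0,1000a)$ is then $\Psi(\eps)a$-close to a ball in $\R^m$, and $d(y_i,y_j)$ is within $\Psi(\eps)a$ of $a|e_i-e_j|$.

Write $y\approx y'$ if $d(y,y')\lesssim h$. We apply maps and this relation to frames pointwise. Along a side of a good pair, generated by $V_w$ say, we have $|w|\int F\lesssim1/\log\ell$. So \ref{lusin} gives two rules, where $o(1)$ now refers to $R\to\infty$.
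\begin{itemize}
\item[(R1)] If the $V_w$-trajectories of $y$ and $y'$ are sides of good pairs and $y\approx y'$, then $\Theta_wy\approx\Theta_wy'$.
\item[(R2)] If the $V_w$-trajectories of all points of an $\eps$-frame $\omega$ are sides of good pairs, then $\Theta_w\omega$ is an $(\eps+o(1))$-frame.
\end{itemize}

\section{Closing up the flows}\label{s:close}

\begin{thm}\label{tori}
Let $M$ be a complete open manifold with $\Ric\ge0$ and dimension $n+q$, where $q\le9$, and let $\pi_1(M)\to\Gamma=\Z^n$ be an epimorphism. There is a set $\mathcal R\subset\Gamma$, spanning a subspace of dimension at least $n-500q$, with the following property. For any $\gamma_1,\dots,\gamma_4\in\mathcal R$ there is a map $\psi\colon T^4\to M$ such that $\psi^*TM$ is trivial and the generators of $\pi_1(T^4)$ are sent to $\gamma_1,\dots,\gamma_4$.
\end{thm}

The elements $\gamma_i$ will depend on the frame we start from, so the frame has to serve all directions at once. We arrange this by moving only along randomly perturbed paths, in the spirit of self-correction \cite{BLR}.

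\begin{proof}
We may assume $n>500q$. Fix a small $\eps=\eps(m)$. Let $\mathbb B_r$ be the ball of radius $r$ about $0\in\R^n$, and put $\rho_j=\ell^{1-j}$ for $0\le j\le95$. Thus $\rho_{94}=a$.

\smallskip
\emph{Step 1: choosing a frame.} A \emph{type} is a nonincreasing sequence $r_0,\dots,r_p$ of numbers $\rho_j$, with $1\le p\le100$ and $r_{p-1}\ge a$. Given a type, choose $u_i\in\mathbb B_{20r_i}$ independently and uniformly. Call $y$ \emph{typical} if, for every type,
\begin{equation}\label{typical}
\operatorname{Prob}\big[(u_{p-1},u_p)\text{ is not $r_{p-1}$-good at }\Theta_{u_{p-2}}\cdots\Theta_{u_0}y\big]\le r_{p-1}^4\ell^{-13}.
\end{equation}
The number of types is bounded, and the flows preserve volume. So by \ref{triangle} and Markov's inequality, typical points have relative volume $1-o(1)$ in $B(o,5R/4)$.

Since $(1+2\cdot0.93)^2>8$, Proposition~\ref{regular} applies with $\beta=0.93$. We take $R$ large from that proposition, used with a tolerance much smaller than $\eps$. By Fubini's theorem and \ref{fields}(2), we can choose a typical $y_0\in B(o,R)$ such that $\theta_{a^2}(y_0)$ is within that tolerance of $1$, $F(y_0)\lesssim1/R$, and typical points have relative volume $1-o(1)$ in $B(y_0,2a)$. By \ref{rigid}, $y_0$ extends to an $\eps$-frame $\omega$ consisting of typical points.

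\smallskip
\emph{Step 2: finding returns.} Let $\mathcal W$ be the set of $w\in\mathbb B_\ell$ such that $(w,u)$ is $\ell$-good at every point of $\omega$ for all $u\in\mathbb B_{20\ell}$ outside a set of relative measure $1/\ell$. By (\ref{typical}), $\mathcal W$ has relative measure $1-o(1)$. Define
\[\mathcal R=\{\gamma:\ \Theta_w\omega\text{ and }\gamma\Theta_{w'}\omega\text{ are $2h$-close for some }w,w'\in\mathcal W\}.\]
For such $\gamma,w,w'$, rule (R1) gives
\[\Theta_{w+u}\omega\approx\Theta_u\Theta_w\omega\approx\gamma\Theta_u\Theta_{w'}\omega\approx\gamma\Theta_{w'+u}\omega\]
for most $u$. So the vector $v=w-w'\in\mathbb B_{2\ell}$ satisfies
\begin{equation}\label{return}
\Theta_{z+v}\omega\approx\gamma\Theta_z\omega
\end{equation}
for all $z\in\mathbb B_{19\ell}$ outside a set of relative measure $O(1/\ell)$.

Next we count $\mathcal R$. Along a $V_w$-trajectory, $\Phi'=Gw$ and $|G'|\lesssim|w|F$. Hence
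\[\Phi(\Theta_wy_0)=\Phi(y_0)+G(y_0)w+O(h)\qquad(w\in\mathcal W).\]
By \ref{fields}(3), we can therefore select $\gtrsim(\ell/h)^{n-2q}$ elements $w\in\mathcal W$ for which the balls $B(\Theta_wy_0,h)$ are disjoint. Each ball has volume $\gtrsim h^m$, by (R2). Their union projects into $B_M(o,2R)$, which has volume $\lesssim R^q$. So the orbit of some point $x$ meets the union in
\[\gtrsim\ell^{n-2q}h^{3q}R^{-q}=\ell^{\,n-381q-o(1)}\]
points $\gamma x$. The corresponding frames $\gamma^{-1}\Theta_w\omega$ lie in $B(x,2a)$, and this ball is covered by $\ell^{o(1)}$ balls of radius $h$. Thus a fraction $\ell^{-o(1)}$ of these frames are pairwise $2h$-close. Differences of the corresponding $\gamma$'s belong to $\mathcal R$, so $\#\mathcal R\ge\ell^{\,n-381q-o(1)}$.

Let $\mathcal R$ span a subspace of dimension $j$. Note that $0\in\mathcal R\subset\Gamma(y_0,3\ell)$. By \ref{sumset}, the $\lfloor R/\ell\rfloor$-fold sumset of $\mathcal R$ has $\gtrsim(R/\ell)^j\#\mathcal R$ elements. Choose $n-j$ standard generators of $\Gamma$ that are independent modulo the span, and add their combinations with coefficients in $[0,R]$. All the resulting elements lie in $\Gamma(o,CR)$. Therefore $R^n\ell^{-j}\#\mathcal R\lesssim R^{n+q}$, and $j\ge n-481q$ for large $R$.

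\smallskip
\emph{Step 3: a periodic grid of frames.} Fix $\gamma_1,\dots,\gamma_4\in\mathcal R$, with vectors $v_1,\dots,v_4$ as in (\ref{return}). Let $\Z^4$ act on $\tM$ through the $\gamma_i$.

For $0\le j\le95$, the \emph{nodes of level $j$} are the points of $(3\ell^j)^{-1}\Z^4$; nodes of different levels count as different. Two distinct nodes of one level are \emph{adjacent} if each coordinate differs by at most one step. The \emph{parent} $\bar\alpha$ of a node $\alpha$ is obtained by rounding its coordinates down to the preceding level. Adjacent nodes have equal or adjacent parents.

Choose $\xi\in\mathbb B_\ell$ and, for each $\Z^4$-orbit of nodes $\alpha$ of level $j$, a vector $\xi_\alpha\in\mathbb B_{\rho_j}$, all independently and uniformly. Put
\[w_\alpha=\xi+\sum_{i=1}^4\alpha_iv_i+\xi_\alpha,\qquad\Theta_{\alpha\alpha'}=\Theta_{w_{\alpha'}-w_\alpha}.\]
Let $\omega_\alpha=\Theta_{w_\alpha}\omega$ for nodes of level $0$ in $[0,1)^4$, and extend equivariantly to all of level $0$. On the other levels put $\omega_\alpha=\Theta_{\bar\alpha\alpha}\omega_{\bar\alpha}$. The whole family is $\Z^4$-equivariant.

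Consider a chain of nodes $\alpha^0,\dots,\alpha^p$, distinct modulo $\Z^4$. Assume that $\alpha^0\in[0,1)^4$ has level $0$, and that each later node is adjacent to its predecessor or is a child of it. Put $u_0=w_{\alpha^0}$ and $r_0=\ell$. For $i\ge1$ put $u_i=w_{\alpha^i}-w_{\alpha^{i-1}}$ and $r_i=\rho_j$, where $j$ is the level of $\alpha^{i-1}$. Then $|u_i|\le20r_i$. For fixed $\xi_{\alpha^p}$, the map
\[(\xi,\xi_{\alpha^0},\dots,\xi_{\alpha^{p-1}})\mapsto(u_0,\dots,u_p)\]
is affine and triangular, with diagonal entries $\pm1$. So the $u_i$ have joint density $\lesssim\prod r_i^{-n}$. Hence (\ref{typical}) holds for them, up to a constant, at each point of $\omega$, whenever $r_0,\dots,r_p$ is a type.

We apply this to the following chains, for all adjacent $\alpha,\alpha'$ with $\alpha\in[0,1)^4$. On level $0$ we take the chain $\alpha,\alpha'$. On level $j+1$ we take the ancestors of $\alpha$ followed by $\alpha,\alpha'$; if $\bar\alpha\ne\bar\alpha'$, we also take the ancestors of $\alpha$ followed by $\bar\alpha',\alpha'$. Level $j+1$ gives $O(\ell^{4j+4})$ chains, all with $r_{p-1}=\rho_j$. So the probability that the last pair of some chain is not good is
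\[\lesssim\sum_j\ell^{4j+4}\rho_j^4\,\ell^{-13}\lesssim\ell^{-5}.\]
Moreover, with probability $1-O(1/\ell)$, at most four applications of (\ref{return}) give $\Theta_{w_{\alpha'}}\omega\approx\omega_{\alpha'}$ for every node $\alpha'$ of level $0$ in $[-1,2)^4$. Fix a choice of the random vectors for which all these pairs are good and all these relations hold.

By (R2), every $\omega_\alpha$ is a $2\eps$-frame. We claim that $\Theta_{\alpha\alpha'}\omega_\alpha\approx\omega_{\alpha'}$ for adjacent nodes. By equivariance we may take $\alpha\in[0,1)^4$. On level $0$ both sides are $\approx\Theta_{w_{\alpha'}}\omega$. On later levels,
\[\Theta_{\alpha\alpha'}\Theta_{\bar\alpha\alpha}\omega_{\bar\alpha}\approx\Theta_{\bar\alpha\alpha'}\omega_{\bar\alpha}\approx\Theta_{\bar\alpha'\alpha'}\Theta_{\bar\alpha\bar\alpha'}\omega_{\bar\alpha}\approx\Theta_{\bar\alpha'\alpha'}\omega_{\bar\alpha'}=\omega_{\alpha'}.\]
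The first two relations come from the two chains. The third comes from the induction hypothesis and (R1); the trajectories starting from $\omega_{\bar\alpha'}$ are sides of the good pairs attached to $(\alpha',\alpha)$. The number of levels is bounded, so the constants stay bounded. On level $95$ we have $|w_\alpha-w_{\alpha'}|\lesssim a/\ell$. So adjacent frames of that level satisfy $\omega_\alpha\approx\omega_{\alpha'}$, and in particular they are $o(a)$ apart.

\smallskip
\emph{Step 4: filling in the grid.} Consider only nodes of level $95$, and write $\omega_\alpha=(y_0^\alpha,\dots,y_m^\alpha)$. By \cite{Col,CC96} there are harmonic $\Psi(\eps)$-splitting maps $U_\alpha\colon B(y_0^\alpha,100a)\to\R^m$ which distort distances by at most $\Psi(\eps)a$ and satisfy $|U_\alpha(y^\alpha_i)-ae_i|\le\Psi(\eps)a$. Choose them equivariantly. For nodes a bounded number of steps apart, these maps almost agree on a frame, so they differ by at most $\Psi(\eps)a$ on $B(y_0^\alpha,90a)$.

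Let $\zeta_\alpha$ be a smooth periodic partition of unity on $\R^4$, with $\zeta_\alpha$ supported within one step of $\alpha$. Put $U_x=\sum\zeta_\alpha(x)U_\alpha$. If $\zeta_\alpha(x)\ne0$, the gradient estimate for the harmonic map $U_x-U_\alpha$ and the Bochner formula show that $U_x$ is a $\Psi(\eps)$-splitting map on $B(y_0^\alpha,30a)$.

The canonical Reifenberg theorem says that a harmonic $\eta$-splitting map $B(y,30a)\to\R^m$ on an $m$-manifold with $\Ric\ge0$ is injective on $B(y,2a)$ and has nonsingular differential there, provided $\eta\le\eta(m)$. See \cite[Theorem 7.10 and its proof]{CJN} and \cite{HH}. Since $U_x$ almost preserves distances and $U_x(y_0^\alpha)$ is close to $0$, it has exactly one zero $\psi(x)$ in $B(y_0^\alpha,2a)$, and this zero lies in $B(y_0^\alpha,a)$. By the implicit function theorem, $\psi\colon\R^4\to\tM$ is smooth. It is equivariant, and the isomorphisms $dU_x\colon T_{\psi(x)}\tM\to\R^m$ form an invariant trivialization of $\psi^*T\tM$. Dividing by $\Z^4$ completes the proof.
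\end{proof}

\section{Applications to vector bundles}\label{s:appl}

\begin{proof}[Proof of~\ref{main1}]
The bundle $kL$ is associated with $P$ and has rank $2k$. Since $k\ge2D+2$ implies $2k\ge4D+3$, Proposition~\ref{exist}(1) applies, except over a nilmanifold with $D(P)=0$. In that case $\pi_1(P)$ is abelian, so it splits over the free abelian fundamental group of the base. Then $L$ is trivial, and \ref{exist}(2) applies to the base with $q=2k\ge4$.
\end{proof}

\begin{proof}[Proof of~\ref{main2}]
Regard $p_1(M)$ as an alternating $4$-form on $\pi_1(M)=\Z^n$. For $\gamma_i$ and $\psi$ as in \ref{tori},
\[p_1(M)(\gamma_1,\dots,\gamma_4)=\lp p_1(\psi^*TM),[T^4]\rp=0.\]
By multilinearity the form vanishes on the span of $\mathcal R$. This span is a rational subspace, so it defines the required subtorus.
\end{proof}

\begin{proof}[Proof of~\ref{sharp}]
The last column follows from \ref{exist}, since $D(P)=2$. For the obstructions, note that $c_1(L)$ has rank at least $n-9000\ge4$ on every subspace of codimension at most $4500$. So neither $c_1(L)$ nor its square vanishes on such a subspace.

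In the first three rows the bundles have rank at most $9$, and $p_1$ of the total space is a nonzero multiple of $c_1(L)^2$. By \ref{main2} there is no complete metric with $\Ric\ge0$. In the last row, apply \ref{tori} to the projection $P\times\mathbb C^k\to T^n$, with $q=2k+1\le9$. The class $c_1(L)$ pulls back to zero on $P$, hence on each torus $\psi$. It would therefore vanish on the span of $\mathcal R$, which is impossible.
\end{proof}

\appendix
\section{Euclidean scales and sumsets}

\begin{lem}\label{flat}
For every $\eps>0$ there is $\Lambda_0(m,\eps)$ with the following property. If $r\le r_0$ and $\Lambda\ge\Lambda_0$, then the set of $(x,v)\in B(o,r_0)\times[0,\Lambda]$ for which $(x,re^{-v})$ is not $\eps$-flat has relative measure at most $\eps$.
\end{lem}

\begin{proof}
Call such $(x,v)$ bad. By \cite{Chr} there are $b=b(m)>0$ and nested partitions of the manifold, up to null sets, into cubes of generations $j=0,1,\dots$. A cube of generation $j$ has diameter $\lesssim re^{-bj}$ and contains a ball of comparable radius.

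Given $\eta>0$, we claim that there is $i_0(m,\eps,\eta)$ such that each cube $Q$ of generation $j$ admits an integer $1\le i\le i_0$ for which the bad set has relative measure at most $\eta$ in $Q\times[bj,b(j+i)]$. If not, rescale a sequence of counterexamples with $i_0\to\infty$ so that $re^{-bj}=1$, and pass to a pointed measured limit. At almost every point of the limit all tangent cones are Euclidean \cite[Theorem 2.1]{CC}. So for a fixed large ball $B$, the pairs $(x,v)\in B\times[0,bi]$ for which $(x,e^{-v})$ is not $\frac\eps{10}$-flat have measure $o(i)$ as $i\to\infty$. Every limit of bad pairs is such a pair. For a fixed large $i$, weak convergence of the measures gives a contradiction.

Apply the claim to each cube of generation $0$ that meets $B(o,r_0)$, then to each of its subcubes of generation $i$, and so on, until $v$ passes $\Lambda$. The resulting boxes have disjoint interiors and cover $B(o,r_0)\times[0,\Lambda]$. So the bad set has measure $\lesssim\eta(\Lambda+bi_0)|B(o,r_0)|$. Take $\eta$ small and $\Lambda_0=bi_0$.
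\end{proof}

\begin{lem}\label{rigid}
If $\theta_s(x)\le1+\eps$, then $(x,\sqrt s)$ is $\Psi(\eps)$-flat, with model space $\R^m$.
\end{lem}

\begin{proof}
Let $s=1$, $K=K_{1/2}(x,\cdot)$ and $G_u=(4\pi u)^{-m/2}e^{-d(x,\cdot)^2/(4u)}$. By Laplacian comparison, $G_u$ is a subsolution of the heat equation. Hence $K\ge G_{1/2}$ and $\int KG_{1/2}\ge(4\pi)^{-m/2}$. Since $\int K^2=K_1(x)$, we get
\[\int(K-G_{1/2})^2\le\int K(K-G_{1/2})\le\eps.\]
The function $K$ has total mass $1$ and uniformly small tails, and balls have at most Euclidean volume. So $\int G_{1/2}\ge1-\Psi(\eps)$. By the Bishop--Gromov inequality, the volume of the ball of any fixed radius about $x$ tends to its Euclidean value as $\eps\to0$. The conclusion follows from \cite{Col}.
\end{proof}

The last lemma and its proof are taken from \cite{MR}.

\begin{lem}\label{sumset}
If a finite set $A\subset\R^n$ has affine span of dimension $j$, then its $\lambda$-fold sumset has at least $c(n)\lambda^j\#A$ elements.
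\end{lem}

\begin{proof}
We may assume $\lambda\ge2j+2$. Triangulate the convex hull of $A$, using all points of $A$ as vertices. There are at least $\#A/(j+1)$ simplices of dimension $j$. After dilation by $\lambda$, the interior of each contains $\binom{\lambda-1}j$ distinct sums of $\lambda$ of its vertices.
\end{proof}

\small
\begin{thebibliography}{AHPT21}

\bibitem[AH18]{AH} L.~Ambrosio and S.~Honda, \emph{Local spectral convergence in $RCD^*(K,N)$ spaces}, Nonlinear Anal. \textbf{177} (2018).

\bibitem[AHPT21]{AHPT} L.~Ambrosio, S.~Honda, J.~Portegies, and D.~Tewodrose, \emph{Embedding of $RCD^*(K,N)$ spaces in $L^2$ via eigenfunctions}, J. Funct. Anal. \textbf{280} (2021).

\bibitem[AHT18]{AHT} L.~Ambrosio, S.~Honda, and D.~Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $RCD^*(K,N)$ spaces}, Ann. Global Anal. Geom. \textbf{53} (2018).

\bibitem[AT14]{AT} L.~Ambrosio and D.~Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE \textbf{7} (2014).

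\bibitem[And90]{And} M.~Anderson, \emph{On the topology of complete manifolds of nonnegative Ricci curvature}, Topology \textbf{29} (1990).

\bibitem[BB86]{BB} L.~B\'erard-Bergery, \emph{Quelques exemples de vari\'et\'es riemanniennes compl\`etes non compactes \`a courbure de Ricci positive}, C. R. Acad. Sci. Paris \textbf{302} (1986).

\bibitem[BBG94]{BBG} P.~B\'erard, G.~Besson, and S.~Gallot, \emph{Embedding Riemannian manifolds by their heat kernel}, Geom. Funct. Anal. \textbf{4} (1994).

\bibitem[BLR93]{BLR} M.~Blum, M.~Luby, and R.~Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993).

\bibitem[BS20]{BS} E.~Bru\`e and D.~Semola, \emph{Constancy of the dimension for $RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem[BW02]{BW1} I.~Belegradek and G.~Wei, \emph{Metrics of positive Ricci curvature on vector bundles over nilmanifolds}, Geom. Funct. Anal. \textbf{12} (2002), arXiv:math/0101106.

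\bibitem[BW04]{BW2} I.~Belegradek and G.~Wei, \emph{Metrics of positive Ricci curvature on bundles}, Int. Math. Res. Not. (2004), arXiv:math/0109167.

\bibitem[CC96]{CC96} J.~Cheeger and T.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

\bibitem[CC97]{CC} J.~Cheeger and T.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997).

\bibitem[Chr90]{Chr} M.~Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. \textbf{60/61} (1990).

\bibitem[CJN21]{CJN} J.~Cheeger, W.~Jiang, and A.~Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. \textbf{193} (2021).

\bibitem[CMS26]{CMS} A.~Cucinotta, M.~Magnabosco, and D.~Semola, \emph{New topological restrictions for spaces with nonnegative Ricci curvature}, arXiv:2601.14231.

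\bibitem[Col97]{Col} T.~Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. \textbf{145} (1997).

\bibitem[FY92]{FY} K.~Fukaya and T.~Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. \textbf{136} (1992).

\bibitem[Ge26]{Ge} J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem[HH22]{HH} H.~Huang and X.-T.~Huang, \emph{Almost splitting maps, transformation theorems and smooth fibration theorems}, arXiv:2207.10029.

\bibitem[KW11]{KW} V.~Kapovitch and B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[LY86]{LY} P.~Li and S.-T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem[MR10]{MR} M.~Matolcsi and I.~Ruzsa, \emph{Sumsets and the convex hull}, Additive number theory, Springer, 2010.

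\bibitem[Ni04]{Ni} L.~Ni, \emph{The entropy formula for linear heat equation}, and \emph{Addenda}, J. Geom. Anal. \textbf{14} (2004).

\bibitem[NPZ26]{NPZ} D.~Navarro, J.~Pan, and X.~Zhu, \emph{Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12}, arXiv:2606.27724.

\bibitem[\"OW94]{OW} M.~\"Ozaydin and G.~Walschap, \emph{Vector bundles with no soul}, Proc. Amer. Math. Soc. \textbf{120} (1994).

\bibitem[Pre26]{Two} \emph{Non-negative second intermediate Ricci curvature and the smooth topology of open manifolds}, preprint, arXiv:2612.49800.

\bibitem[SC92]{SC} L.~Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. \textbf{36} (1992).

\bibitem[SZ06]{SZ} P.~Souplet and Q.~S.~Zhang, \emph{Sharp gradient estimate and Yau's Liouville theorem for the heat equation on noncompact manifolds}, Bull. London Math. Soc. \textbf{38} (2006).

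\bibitem[Wei88]{Wei} G.~Wei, \emph{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. \textbf{19} (1988).

\end{thebibliography}
\end{document}
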